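\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\lessapprox}
\begin{document}

\title[2D Gross-Pitaevskii equation]{Global well-posedness for the 2D Gross-Pitaevskii equation for all subcritical perturbations of a nondecaying background}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Gross-Pitaevskii equation in two space dimensions is shown to be globally well-posed for data in $1+H^s$ for every $s>0$, which is the whole subcritical range. The constant $1$ may be replaced by a finite energy function, a vortex configuration, a line soliton or a smooth periodic solution. Uniqueness is unconditional for $s>1/3$. The proof uses the I-method without $L^2$-conservation. Its main new ingredient is a weighted estimate for waves in a potential, obtained from the Loomis-Whitney inequality on many scales.
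\end{abstract}
\maketitle

\section{Introduction and main results}
We study the Gross-Pitaevskii equation in the plane,
\begin{equation}\label{GP}
i\partial_t\Psi+\Delta\Psi=(|\Psi|^2-1)\Psi ,\qquad \Psi:\R^{1+2}\to\mathbb C .
\end{equation}
It describes condensates and superfluids \cite{Gr}, \cite{P}, and the solutions of physical interest do not tend to zero at infinity. Its formally conserved energy is $\int\frac12|\nabla\Psi|^2+\frac14(|\Psi|^2-1)^2dx$.

The function $\psi=e^{-it}\Psi$ solves $i\partial_t\psi+\Delta\psi=F(\psi):=|\psi|^2\psi$. We call $U$ a \emph{background} if
$$U\in C^1(\R,C_b^k(\R^2)),\qquad f:=i\partial_tU+\Delta U-F(U)\in C^0(\R,H^k(\R^2))\qquad\text{for all }k .$$
The perturbation $u=\psi-U$ then has to solve
\begin{equation}\label{eq}
i\partial_tu+\Delta u=\N(u):=F(U+u)-F(U)-f,\qquad u(0)=u_0 .
\end{equation}
Examples of backgrounds are:
\begin{itemize}
\item $e^{-it}$, and more generally $e^{-it}U_0$, where $U_0$ is the low frequency part of a function $\Psi_0$ of finite energy (then $\Psi_0-U_0\in H^1$);
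\item $e^{-it}U_0$ with $U_0$ smooth and equal to $e^{in\arg x}$ for large $|x|$ (vortices);
\item the line soliton $e^{-it}\tanh(x_1/\sqrt2)$, plane waves, and all smooth doubly periodic solutions, which are global by \cite{B}.
\end{itemize}
The $L^2$-norm of $u$ is not conserved. Formally one only has
$$\frac d{dt}\|u\|_{L^2}^2\lesssim\int|u|^3+|u|^2+|f||u|\,dx ,$$
and the right hand side is not controlled by rough Sobolev norms.

At the regularity of the energy the two-dimensional problem is well understood. Global well-posedness is due to Bethuel and Saut \cite{BS} in $1+H^1$, to G\'erard \cite{Ge} in the energy space and to Bethuel and Smets \cite{BSm} in the presence of vortices; see also \cite{Ga}, \cite{AHM}. Below the energy space, Pecher \cite{Pe} treated $1+H^s(\R^3)$ for $s>5/6$. On the line, complete integrability gives global results for rough data \cite{KL} and for nondecaying data \cite{Kl}, and $H^1$-perturbations of periodic solutions were treated in \cite{KK}. For $U=0$ Dodson \cite{D} proved global well-posedness in $L^2(\R^2)$, relying on the conserved mass; a new proof is in \cite{W}. For a nonvanishing background in the plane we know of no large data global result with $s<1$. We obtain all $s>0$.

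\begin{theorem}\label{T1}
Let $U$ be a background, $s>0$, $T>0$ and $u_0\in H^s(\R^2)$. Then \eqref{eq} has a unique solution in $C^0([0,T],H^s)\cap L^4([0,T]\times\R^2)$. The map $u_0\mapsto u\in C^0([0,T],H^s)$ is Lipschitz on bounded sets. In particular \eqref{GP} has a global solution for all data $\Psi_0+u_0$ with $\Psi_0$ of finite energy and $u_0\in H^s$.
\end{theorem}

\begin{theorem}\label{T2}
For $s>1/3$ the solution in Theorem \ref{T1} is the only one in $C^0([0,T],H^s(\R^2))$.
\end{theorem}

The value $s=0$ is scaling critical. It is not covered by our proof.

We use the I-method of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} in the way of \cite{Pe}: there is no rescaling, and the missing $L^2$-conservation is replaced by a Gronwall argument based on the modified energy. Summing increments over local existence intervals loses too much for small $s$. From Su and Zhao \cite{SZ}, who reached $s>1/2$ for the cubic equation in $H^s(\R^3)$, we take the idea of pairing high frequency mass with low frequency energy across hyperplanes, and of iterating in the frequency threshold. Such pairings are related to the bilinear identities of Planchon and Vega \cite{PV}.

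In the plane this pairing is not enough. The low frequency potential is not small along rays and can act as a wave guide, so we do not try to prove long time Strichartz estimates. Instead we control the total force exerted on a high frequency wave. If $e$ is the low frequency energy density, the force density is of size $e^{3/4}$, and Proposition \ref{PW} bounds the corresponding weighted norm of the wave in terms of the force itself. Its proof adapts Guth's induction on scales for the multilinear Kakeya inequality \cite{Gu} and the broad-narrow decomposition of Bourgain and Guth \cite{BG}. One term is removed by a normal form; see \cite{GNT} for normal forms for \eqref{GP}.

Theorem \ref{T2} follows from Theorem \ref{T1} and the next proposition, whose argument goes back to Kato \cite{K}. We use the Strichartz estimates (see \cite{C})
$$\|u\|_{L^q_tL^p_x}\lesssim\|u(0)\|_{L^2}+\|(i\partial_t+\Delta)u\|_{L^{\tilde q'}_tL_x^{\tilde p'}},\qquad \tfrac1q+\tfrac1p=\tfrac1{\tilde q}+\tfrac1{\tilde p}=\tfrac12,\quad q,\tilde q>2 .$$

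\begin{prop}\label{PU}
Problem \eqref{eq} has at most one solution in $C^0_tL^2_x\cap L^4_{t,x}$. For $s>1/3$ every solution in $C^0([0,T],H^s)$ belongs to $L^4_{t,x}$.
\end{prop}
\begin{proof}
Let $u,u'$ be two solutions. Estimate the cubic and quadratic terms of $\N(u)-\N(u')$ in $L^{4/3}_{t,x}$ and the linear ones in $L^1_tL^2_x$. On short intervals this bounds the $L^\infty_tL^2_x\cap L^4_{t,x}$-norm of $u-u'$ by half of itself. If $s>1/3$, then $\N(u)\in L^\infty_t(L^p_x+L^2_x)$ for some $p\in(1,2)$ by Sobolev's embedding, so $u\in L^4_{t,x}$ by Strichartz' estimate.
\end{proof}

We fix some notation. The frequencies $K,L,M,N$ are powers of $2$. The operator $P_{\le K}$ has the symbol $\chi(\xi/K)$, where $\chi$ is smooth and radial, $\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$. We write $u_{\le K}=P_{\le K}u$, $u_{>K}=u-u_{\le K}$ and $u_K=u_{\le K}-u_{\le K/2}$. The spectrum of a function is the support of its spatial Fourier transform, and $(z,z')=\operatorname{Re}(z\overline{z'})$.

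A star denotes an average
$$h^*=(\mu*|h|^2)^{1/2},$$
where $\mu$ is a time independent probability measure on $\R^2$. The measure may change at each occurrence, and all estimates are uniform in it. Translates of $|h|$, and $|k*h|$ with $\|k\|_{L^1}\le1$, are bounded by such averages.

Fix a radial $\phi\sim\langle x\rangle^{-10}$ with $\int\phi=1$, $|\nabla\phi|\lesssim\phi$ and spectrum in the unit ball. (Convolve $\langle x\rangle^{-10}$ with a nonnegative Schwartz function with small spectrum.) Put $\phi_r=r^{-2}\phi(\cdot/r)$. Then $\phi_r*\phi_\lambda\lesssim\phi_\lambda$ for $\lambda\ge r$. If $h$ has spectrum in $B(\xi,C/r)$ and $\lambda\ge r$, reproducing kernels give
\begin{equation}\label{loc}
|h|^p\lesssim\phi_r*|h|^p\ \ (p=1,2),\qquad \phi_\lambda*|(\nabla-i\xi)h|^2\lesssim r^{-2}\phi_\lambda*|h|^2 .
\end{equation}
The \emph{$r$-caps} $\theta$ are the supports of a smooth partition of unity obtained by translating a bump function of width $1/r$ to the points $\xi_\theta\in r^{-1}\mathbb Z^2$. The corresponding multipliers are $P_\theta$, and $w_\theta=P_\theta w$. Parseval's identity on squares of side $2\pi r$ gives the well-known bound
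\begin{equation}\label{sq}
\sum_\theta|P_\theta h(x)|^2\lesssim\int r^{-2}\langle(x-y)/r\rangle^{-100}|h(y)|^2dy .
\end{equation}

Section 2 contains the local theory. In Section 3 we deduce Theorem \ref{T1} from an almost conservation law. Section 4 proves the weighted estimates, and in Section 5 we use them to prove the almost conservation law.

\section{Local well-posedness}
From now on $s$, $T$, $U$ and a bound for $\|u_0\|_{H^s}$ are fixed, and implicit constants may depend on them. We put
$$\sigma=\min(s/2,1/4),\qquad S^p=L^\infty_tH^p\cap L^4_tH^{p,4},\qquad N^p=L^1_tH^p+L^{4/3}_tH^{p,4/3}.$$

\begin{theorem}\label{LWP}
Let $u(t_0)\in H^s$ and $J=[t_0,t_0+\delta]\subset[0,T]$, where $\delta\le c(1+\|u(t_0)\|_{H^\sigma})^{-2/\sigma}$. Then the equation has a solution $u\in C^0(J,H^s)$ with
$$\|u\|_{S^p(J)}\lesssim1+\|u(t_0)\|_{H^p}\ \ (p=\sigma,s),\qquad \|\N(u)\|_{N^\sigma(J)}\lesssim\delta^\sigma(1+\|u(t_0)\|_{H^\sigma})^3 .$$
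It depends Lipschitz continuously on $u(t_0)$ in bounded subsets of $H^s$.
\end{theorem}
\begin{proof}
Interpolation, Sobolev's embedding and H\"older's inequality in time give $\|u\|_{L^4_{t,x}}\lesssim\delta^{\sigma/2}\|u\|_{S^\sigma}$. By the fractional Leibniz rule
$$\||u|^2u\|_{N^p}\lesssim\|u\|_{L^4_{t,x}}^2\|u\|_{S^p},\qquad \|U|u|^2\|_{N^p}+\|\bar Uu^2\|_{N^p}\lesssim\delta^{1/2}\|u\|_{L^\infty_tL^2_x}\|u\|_{S^p}.$$
The other terms are estimated in $L^1_tH^p$. Hence
$$\|\N(u)\|_{N^p}\lesssim\delta^\sigma(1+\|u\|_{S^\sigma})^2(1+\|u\|_{S^p}).$$
The Duhamel map is therefore a contraction in the metric of $S^0$ on the set defined by the two stated bounds for $u$. The same multilinear estimates for differences, on subintervals whose length depends on the $H^s$-norm, give the Lipschitz dependence.
\end{proof}

Thus it remains to bound $\|u(t)\|_{H^\sigma}$ a priori.

\section{Proof of Theorem \ref{T1}}
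Let $D$ be a large power of $2$, to be fixed in Section 5. For a given frequency $K$ put
$$U'=P_{\le K/D}U,\qquad a=u_{\le K},\qquad v=U'+a ,$$
and define the modified energy $E_K(t)=\int e_K\,dx$ by
$$e_K=\tfrac12|\nabla a|^2+\tfrac14(|v|^2-|U'|^2)^2+(1+\tfrac12|U'|^2)|a|^2\ \sim\ |\nabla a|^2+|a|^2+|a|^4 .$$
Let $N$ be large, and assume that on an interval of existence $[0,T']\subset[0,T]$
\begin{equation}\label{boot}
E_N(t)\le N^{2-2\sigma},\qquad\|u_{>N}(t)\|_{H^\sigma}\le1 .
\end{equation}
We write
$$m_K=K^{-2\sigma},\qquad b_K=(1+|u_{\le K}|^4+|\nabla u_{\le K}|^2)^{1/2}.$$
By \eqref{boot} and Bernstein's inequality, $\|u\|_{H^\sigma}\lesssim N$ and $E_K\lesssim N^{2-2\sigma}$ for $K\le N$. For $K\gtrsim N$ we have
\begin{equation}\label{bern}
\|u_K\|_{L^2}^2\lesssim m_K,\qquad\|u_{\le K}\|_{L^\infty}\lesssim K^{1-\sigma}\log K,\qquad\|b_K\|_{L^\infty}\lesssim K^2 .
\end{equation}
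Moreover, if $K\gtrsim N$ and $P=p(-i\nabla/K)$ with $p\in C_0^\infty$, then
\begin{equation}\label{rem}
P\N(u)=P\big(F(U'+u)-F(U')-f\big)+\mathcal R,\qquad\|\mathcal R\|_{H^2}\lesssim K^{-10}.
\end{equation}
Indeed, each term of $\mathcal R$ is linear or quadratic in $u$ and contains a factor $U-U'=O(K^{-100})$.

Now let $P=P_{\le K}$ and
$$G=PF(U'+u)-F(v),\quad Y=\Delta a-F(v)+F(U'),\quad Z=F(v)-F(U')+2a .$$
Then $\partial_ta=i(Y-G+Pf-\mathcal R)$. The derivative of $e_K-\frac12|\nabla a|^2$ with respect to $a$ is $Z$. Using $(Y,iY)=0$ we find
\begin{equation}\label{en}
\partial_te_K+\dv j_K=q_K+q_K',
\end{equation}
where
$$j_K=-(\nabla a,iY)-2(a,i\nabla a),\qquad q_K=-(\nabla a,i\nabla G)-(Z,iG).$$
The term $q'_K$ consists of $-2(a,i(F(v)-F(U')))$, the term containing $\partial_tU'$, and the contributions of $Pf-\mathcal R$. The first two are $O(|a|^2+|a|^3)$. Hence
\begin{equation}\label{qp}
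\|q_K'(t)\|_{L^1}\lesssim1+E_K(t).
\end{equation}
The following almost conservation law is proved in Section 5.

\begin{prop}\label{PA}
If $N$ is sufficiently large, then \eqref{boot} implies
$$\int_0^{T'}\Big|\int q_N\,dx\Big|dt\le N^{2-2\sigma-\sigma/4},\qquad\|u_K(t)\|_{L^2}^2\lesssim\|u_K(0)\|_{L^2}^2+K^{-\sigma/4}m_K$$
for all $K>N$ and $0\le t\le T'$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{T1}]
We have $E_N(0)\lesssim N^{2-4\sigma}$ by the Gagliardo-Nirenberg inequality, and $\|u_{>N}(0)\|_{H^\sigma}\lesssim N^{-\sigma}$. As long as \eqref{boot} holds, Proposition \ref{PA}, \eqref{en}, \eqref{qp} and Gronwall's lemma give
$$E_N(t)\lesssim N^{2-2\sigma-\sigma/4},\qquad\|u_{>N}(t)\|^2_{H^\sigma}\lesssim N^{-\sigma/4}.$$
For large $N$ this improves \eqref{boot}. By continuity \eqref{boot} holds on every interval of existence in $[0,T]$, so $\|u(t)\|_{H^\sigma}\lesssim N$. Theorem \ref{LWP} can now be iterated with steps of equal length up to time $T$. Uniqueness is Proposition \ref{PU}.
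\end{proof}

\section{Weighted estimates for a wave in a potential}
A \emph{flow} with velocity $V\in\R^2$, spread $\alpha$ and source $S\in L^1_{t,x}$ is a function $0\le\rho\in L^\infty_tL^1_x$ with
$$(\partial_t+V\cdot\nabla)\rho+\dv j=S,\qquad|j|\le\alpha\rho .$$
Convolution in $x$ with a probability measure preserves velocity and spread. If $\rho$ is a flow on $[t_0,t_1]$ and $S=S_+-S_-$, then
\begin{equation}\label{maj}
\rho+\int_{t_0}^tS_-(t',x-(t-t')V)\,dt'+\int_t^{t_1}S_+(t',x-(t-t')V)\,dt'
\end{equation}
is a flow without source which majorizes $\rho$. It has the same velocity and spread, and mass at most $\|\rho\|_{L^\infty_tL^1_x}+\|S\|_{L^1}$. We extend it to all times by translation with velocity $V$.

Put $\gamma_\lambda(y)=\lambda^{-1}\langle y/\lambda\rangle^{-2}$ for $y\in\R$. Note that $\phi_\lambda(x)\lesssim\lambda^{-1}\gamma_\lambda(x\cdot n)$ for every unit vector $n$.

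\begin{lemma}\label{LH}
Let $\rho_1,\rho_2$ be flows with $d=|V_1-V_2|\ge2(\alpha_1+\alpha_2)$, and let $\rho_1$ have compact support in time. With $n=(V_1-V_2)/d$,
$$\iiint\gamma_\lambda((x-y)\cdot n)\rho_1(t,x)\rho_2(t,y)\,dxdydt\lesssim\frac1d\int\|\rho_1\|_{L^1_x}\|S_2\|_{L^1_x}+\|\rho_2\|_{L^1_x}\|S_1\|_{L^1_x}\,dt .$$
\end{lemma}
\begin{proof}
Replace $\gamma_\lambda$ by its bounded primitive in the integral over $x,y$, and differentiate in $t$. The transport terms give at least $d/2$ times the inner integral on the left. The other terms contain a source. Now integrate in $t$.
\end{proof}

A \emph{wave} on an interval $J$ is a function $w\in C^0(J,L^2)$ with spectrum in a fixed ball which solves
$$(i\partial_t+\Delta-W)w=g$$
with a real and bounded potential $W$. We measure it by
$$X(w)=\|w\|^2_{L^\infty_tL^2_x}+\sup\int_J\int|\nabla W|(w^*)^2+|g|w^*\,dxdt,$$
where the supremum is over all averages.

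\begin{prop}\label{PW}
Let $\epsilon>0$, $C_0\ge1$, $\Theta\ge2$ and $|J|\le\Theta$.

{\rm(a)} There is $\beta_0=\beta_0(\epsilon,C_0)>0$ with the following property. Let $w$ be a wave with spectrum in $B(\xi_0,\beta_0)$ and $X(w)\le X$. Let $e$ be a flow without source, with mass at most $1$, spread $\beta_0$ and velocity $V_0$, where $C_0^{-1}\le|2\xi_0-V_0|\le C_0$. Then
$$\iint e^{3/4}|w|^2\lesssim\Theta^\epsilon X .$$

{\rm(b)} If $w,w',w''$ are waves with $X(w),X(w'),X(w'')\le X$, then
$$\iint|w|^2|\nabla(w'\overline{w''})|\lesssim\Theta^\epsilon X^2,\qquad\iint|w|^5\lesssim\Theta^\epsilon X^{5/2}.$$
\end{prop}

We continue each wave beyond $J$ as a free solution, with $W=0$, and cut it off within unit time. This changes $X(w)$ by a bounded factor. So waves are defined for all $t$ and have compact support in time.

\begin{lemma}\label{LC}
Let $r\gtrsim1$. For each $r$-cap $\theta$ the function $\rho_\theta=\phi_r*|w_\theta|^2$ is a flow with velocity $2\xi_\theta$ and spread $C/r$. Its source is bounded by
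$$S_\theta=2\phi_r*|\im(\overline{w_\theta}P_\theta(Ww+g))| ,$$
and
$$\sum_\theta\|S_\theta\|_{L^1_{t,x}}\lesssim r\log(2+r)X(w).$$
\end{lemma}
\begin{proof}
The first assertion follows from the local mass identity for $w_\theta$ and \eqref{loc}.

Write $w^{[r]}=(\phi_r*|w|^2)^{1/2}$ and $W_0=P_{\le1/r}W$. At the point $x$ we may replace $W$ by $W-W_0(x)$, since $W_0(x)$ is real. By Cauchy-Schwarz and \eqref{sq} we must then estimate $w^{[r]}$ times the $\ell^2_\theta$-norm of $P_\theta((W-W_0(x))w+g)(x)$, over the $O(r^2)$ caps which meet the spectrum of $w$.

The term $g$ contributes at most $Cr\,\phi_r*|g|$ to this norm. Since
$$|W_0(y)-W_0(x)|\lesssim r\langle(x-y)/r\rangle^{11}(\phi_r*|\nabla W|)(x),$$
the term $W_0-W_0(x)$ contributes at most $Cr(\phi_r*|\nabla W|)w^{[r]}$, by \eqref{sq}.

There remain $O(\log(2+r))$ dyadic pieces $W_\lambda$ of frequency $1/\lambda$ with $1\lesssim\lambda\le r$, because higher frequencies do not contribute. We have
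$$|W_\lambda(y)|\lesssim\lambda^{-1}\int\langle(y-z)/\lambda\rangle^{-100}|\nabla W(z)|\,dz .$$
By \eqref{sq} and Minkowski's inequality in $z$, each piece contributes at most
$$C\int r^{-1}\langle(x-z)/r\rangle^{-10}|\nabla W(z)|\,w^{[\lambda]}(z)\,dz\lesssim r\,\phi_r*(|\nabla W|w^{[\lambda]})(x).$$
Multiply by $w^{[r]}$, integrate, and move $\phi_r$ to the other factor. Each of the resulting terms is $\lesssim rX(w)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PW}(b)]
Let $\Pi_r$ be the Littlewood-Paley projection to $1/r\le|\xi|\le4/r$, where $1\lesssim r\le\Theta$. We claim that for $\lambda\ge r$
\begin{equation}\label{bil}
\big\|\phi_\lambda*|\Pi_r(w'\overline{w''})|\big\|^2_{L^2_{t,x}}\lesssim r^2\lambda^{-1}\log\Theta\;X^2 .
\end{equation}
Use $C'r$-caps with a large constant $C'$, and put $a_\theta^2=\phi_\lambda*(\rho'_\theta+\rho''_\theta)$. The function on the left is bounded by $C\sum a_\theta a_{\theta'}$, summed over $1/(2r)\le|\xi_\theta-\xi_{\theta'}|\le5/r$.

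Given any cap $\theta_0$, one member of each such pair is \emph{far} from $\theta_0$, meaning that the centres have distance at least $1/(4r)$. So the square of the sum is $\lesssim(\sum a_\theta^2)(\sum_{\theta\text{ far from }\theta_0}a_\theta^2)$. Averaging over $\theta_0$ with weights proportional to $a_{\theta_0}^2$, we see that it is $\lesssim\sum a_\theta^2a_{\theta_0}^2$, summed over all far pairs. Lemmas \ref{LH} and \ref{LC} bound the integral of this by $C(r/\lambda)\cdot X\cdot r\log\Theta\,X$. This proves \eqref{bil}.

Now decompose $|w|^2$ and $w'\overline{w''}$ dyadically. Frequencies $\lesssim1/\Theta$ are harmless by Bernstein's inequality. For the others, \eqref{loc} and \eqref{bil} with $\lambda=\max(r,r')$ give
\begin{align*}
\iint\big|\Pi_{r'}|w|^2\big|\,|\nabla\Pi_r(w'\overline{w''})|&\lesssim r^{-1}\big\|\Pi_{r'}|w|^2\big\|_{L^2}\big\|\phi_\lambda*|\Pi_r(w'\overline{w''})|\big\|_{L^2}\\
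&\lesssim\log\Theta\,X^2 .
\end{align*}
Finally $\|\Pi_r|w|^2\|_{L^\infty}\lesssim r^{-2}X$, so \eqref{bil} gives $\iint|\Pi_r|w|^2|^{5/2}\lesssim\log\Theta\,X^{5/2}$. There are $O(\log\Theta)$ values of $r$ and of $r'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PW}(a)]
Let $\kappa$ be a large constant and $\beta_0=\kappa^{-2}$. In this proof $C$ depends only on $C_0$, whereas the constants in $\lesssim$ may depend on $\kappa$.

We pass to the frame moving with velocity $V_0$, and let $2\xi_0-V_0$ point along the positive $x_1$-axis. Then $e$ has velocity $0$, and $\rho_\theta$ has velocity $V_\theta=2\xi_\theta-V_0$. Put $e_r=\phi_r*e$ and
$$\mathbf e_\lambda(t,x_1)=\int\gamma_\lambda(x_1-y_1)e_r(t,y)\,dy .$$
The function $\phi_{1/\beta_0}*|w|^2\gtrsim|w|^2$ is a flow with spread $C\beta_0$ and source $\lesssim X$ in $L^1$. So Lemma \ref{LH} gives, uniformly in $\lambda$, $r$ and the shifts $t',x_1'$,
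\begin{equation}\label{hs}
\iint(w^*)^2\,\mathbf e_\lambda(t+t',x_1+x_1')\lesssim X,\qquad\iint(w^*)^2e_r\lesssim X/r .
\end{equation}

\smallskip\noindent{\bf 1. A trilinear estimate.}
Let $\kappa\le r\le\Theta$ and $R=\kappa^3r$. Call two $R$-caps $\nu_1,\nu_2$ which meet the spectrum of $w$ \emph{transversal} if
$$1/(\kappa r)\le d:=|V_{\nu_1}-V_{\nu_2}|\le C/r$$
and the angle between $V_{\nu_1}$ and $V_{\nu_2}-V_{\nu_1}$ lies in $[\pi/4,3\pi/4]$. Each cap belongs to $O_\kappa(1)$ such pairs. We show
\begin{equation}\label{tri}
\sum_{\text{transversal pairs}}\iint(e_r\rho_{\nu_1}\rho_{\nu_2})^{1/2}\lesssim\Theta^{\epsilon/2}rX .
\end{equation}

For a fixed pair write $V_i=V_{\nu_i}$ and introduce space-time coordinates $z$ by
$$(t,x)=z_0(1,0)+d^{-1}z_1(1,V_1)+d^{-1}z_2(1,V_2).$$
If $(t,x)=t(1,V_1)+(0,y)$, then $y=z_2(V_2-V_1)/d-z_0V_1$. By transversality
\begin{equation}\label{geo}
C^{-1}|z|\le d|t|+|y|\le C|z| ,
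\end{equation}
and the same holds with $V_2$ in place of $V_1$. Put $\rho_0=e_r$, $S_0=0$, and $\rho_i=\rho_{\nu_i}$, $S_i=d^{-1}S_{\nu_i}$ for $i=1,2$. By \eqref{geo} the three flows satisfy
$$|\partial_{z_i}\rho_i+\dv_zj_i|\le S_i,\qquad|j_i|\le C\kappa^{-2}\rho_i\le\kappa^{-1}\rho_i .$$
An upper index $\lambda$ denotes convolution with the probability density proportional to $\langle z/\lambda\rangle^{-20}$. Then
\begin{equation}\label{ode}
|\partial_{z_i}\rho_i^\lambda|\le C(\kappa\lambda)^{-1}\rho_i^\lambda+S_i^\lambda .
\end{equation}
Let $\mathcal J(\lambda)$ be the sum over all transversal pairs of $\iint(\rho_0^\lambda\rho_1^\lambda\rho_2^\lambda)^{1/2}dxdt$.

Tile space-time by cubes of side $\kappa\lambda$ in the coordinates $z$. On such a cube, \eqref{ode} gives $\rho_i^\lambda\le CF_i$, where $F_i$ is the mean of $\rho_i^\lambda+\kappa\lambda S_i^\lambda$ in the variable $z_i$. The Loomis-Whitney inequality \cite{LW} states that the mean of $(F_0F_1F_2)^{1/2}$ over the cube is at most the square root of the product of the three means. For $h\ge0$, the mean of $h^\lambda$ is at most $Ch^{\kappa\lambda}$ at any point of the cube.

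We use these facts on the cubes at whose centre $\kappa\lambda S_i^{\kappa\lambda}\le\rho_i^{\kappa\lambda}$ for $i=1,2$. On every other cube we use only $\rho_i^\lambda\lesssim\rho_i^{\kappa\lambda}$, and bound one of the factors $\rho_1^{\kappa\lambda},\rho_2^{\kappa\lambda}$ by its source. By Cauchy-Schwarz and Lemma \ref{LC},
\begin{equation}\label{rec}
\mathcal J(\lambda)\le C\mathcal J(\kappa\lambda)+C_\kappa\Big(\sum\iint\rho_0^{\kappa\lambda}(\rho_1^{\kappa\lambda}+\rho_2^{\kappa\lambda})\Big)^{1/2}(\lambda r^2\log\Theta\,X)^{1/2}.
\end{equation}

Next we claim that
\begin{equation}\label{mix}
\sum\iint\rho_0^\lambda(\rho_1^\lambda+\rho_2^\lambda)\lesssim X/\lambda .
\end{equation}
By \eqref{geo}, $\rho_0^\lambda(t,x)$ is bounded by $C\lambda^{-1}$ times the mean of $\mathbf e_\lambda(t+t',x_1+ct')$ with weight $\langle t'/(r\lambda)\rangle^{-5}$, up to a factor depending on $\kappa$. Here $c\in[1/(2C_0),2C_0]$ is the first component of $V_1$. The primitive $Q=\int_{-\infty}^{x_1}\mathbf e_\lambda$ is increasing in $x_1$ and satisfies $|\partial_tQ|\le\beta_0\mathbf e_\lambda$. Hence for all $l>0$
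\begin{align*}
\int_{-l}^l\mathbf e_\lambda(t+t',x_1+ct')\,dt'&\le C\big(Q(t+l,x_1+2C_0l)-Q(t-l,x_1-2C_0l)\big)\\
&\le C\int_{-l}^l\mathbf e_\lambda(t+t',x_1+2C_0t')\,dt' .
\end{align*}
So $\rho_0^\lambda$, and likewise $(\rho_0^\lambda)^\lambda$, is $\lesssim\lambda^{-1}$ times an average of translates of $\mathbf e_\lambda$ which does not depend on the pair. Since $\sum_\nu\rho_\nu\lesssim\phi_R*|w|^2$ by \eqref{sq}, the claim \eqref{mix} follows from \eqref{hs}.

Thus the last term in \eqref{rec} is $\lesssim r\log\Theta\,X$. For $\lambda\ge\Theta$ we have $\rho_0^\lambda\lesssim\Theta^{-2}$ and hence $\mathcal J(\lambda)\lesssim X$. Iterating \eqref{rec} at most $1+\log\Theta/\log\kappa$ times gives $\mathcal J(R)\lesssim\Theta^{\epsilon/2}rX$, if $\kappa$ is large.

It remains to pass to the unaveraged functions. Both $\rho_2$ and $S_2$ change by bounded factors under spatial translations of length $R$, and $|\partial_{z_2}\rho_2|\le CR^{-1}\rho_2+S_2$. By \eqref{geo} this implies $\rho_2\lesssim\rho_2^R+RS_2^R$. The function $\rho_2^R$ is essentially constant on cubes of side $R$, so by Cauchy-Schwarz it contributes $\lesssim\mathcal J(R)$ to \eqref{tri}. By \eqref{hs} and Lemma \ref{LC}, the source contributes $\lesssim(X/r)^{1/2}(r^3\log\Theta\,X)^{1/2}$. This proves \eqref{tri}.

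\smallskip\noindent{\bf 2. Induction on the spatial scale.}
Put $\mathcal I(r)=\iint e_r^{3/4}|w|^2$. By \eqref{loc} and Jensen's inequality $\iint e^{3/4}|w|^2\lesssim\mathcal I(\kappa)$. For $r\ge\Theta$ we have $e_r\lesssim\Theta^{-2}$ and so $\mathcal I(r)\lesssim X$. For large $\kappa$ it therefore suffices to prove
\begin{equation}\label{rec2}
\mathcal I(r)\le C\mathcal I(\kappa r)+C_\kappa\Theta^{\epsilon/2}X\qquad(\kappa\le r\le\Theta).
\end{equation}

We have $e_r^{3/4}\le re_r+\omega$ with $\omega=\min(e_r,r^{-4})^{3/4}$. The first term is handled by \eqref{hs}. The weight $\omega$ satisfies
$$\omega\le r^{-3},\qquad\omega\le r^{-1}e_r^{1/2}.$$
It changes by a factor at most $C$ under spatial translations of length $r$. The same is true for time translations of length $\kappa r$, because $|\partial_te_r|\le C\beta_0e_r/r$. Using $r$-caps and the spectrum of $\phi_r$ we get
$$\iint\omega|w|^2\le C\iint\omega\,\phi_r*|w|^2\le C\sum_\theta\iint\omega\rho_\theta .$$

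By Lemma \ref{LC}, $|(\partial_t+V_\theta\cdot\nabla)\rho_\theta|\le Cr^{-2}\rho_\theta+S_\theta$. For $|t'|\le\kappa r\le r^2$ we transport $\rho_\theta$ by $t'(1,V_\theta)$ and $\omega$ by $t'(1,0)$. This gives
$$\iint\omega\rho_\theta\le C\iint\omega(t,x)\rho_\theta(t,x+t'V_\theta)+C\kappa r^{-2}\|S_\theta\|_{L^1}.$$
The last terms sum to $\lesssim X$. Average over $t'$, and majorize the average by a nonnegative Schwartz kernel in $t'$ with compact spectrum. We are left with $C\sum_\theta\iint\omega\,k_\theta*|w_\theta|^2$. Here $k_\theta\ge0$, $k_\theta*\phi_{\kappa r}\le C\phi_{\kappa r}$, and the spectrum of $k_\theta$ lies in the strip $|\zeta\cdot V_\theta|\le1/(\kappa r)$.

Now write $w_\theta=\sum_\tau P_\theta w_\tau$ with $\kappa r$-caps $\tau$, and expand $|w_\theta|^2$. A pair $\tau,\tau'$ contributes only if both caps meet $\theta$ and $|(\xi_\tau-\xi_{\tau'})\cdot V_\theta|\le C/(\kappa r)$. Let $C''$ be a large constant depending only on $C_0$.

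The pairs with $|\xi_\tau-\xi_{\tau'}|\le C''/(\kappa r)$ contribute, by \eqref{loc}, \eqref{sq} and Jensen's inequality, at most
$$C\iint\omega\sum_\tau\phi_{\kappa r}*|w_\tau|^2\le C\iint\omega\,\phi_{\kappa r}*|w|^2\le C\mathcal I(\kappa r).$$
For the other pairs $\xi_\tau-\xi_{\tau'}$ is nearly orthogonal to $V_\theta$. After splitting $w_\tau$ and $w_{\tau'}$ into $R$-caps, only transversal pairs occur. By \eqref{loc} each of them contributes $\lesssim\iint\omega(\rho_{\nu_1}\rho_{\nu_2})^{1/2}$. Since $\omega\le r^{-1}e_r^{1/2}$, estimate \eqref{tri} proves \eqref{rec2}.
\end{proof}

\section{Estimates for the modified energy}
We assume \eqref{boot} throughout. The constants are chosen in the following order. First $\epsilon$ is a small absolute multiple of $\sigma$. Then $\beta_0=\beta_0(\epsilon,2^{20})$ is given by Proposition \ref{PW}, and $\beta$ is a small absolute multiple of $\beta_0$. Next $D\ge2^{30}/\beta$ and $\Gamma\gg1/\beta$ are powers of $2$. The parameter $N$ is chosen last.

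All frequencies below are $\gtrsim N$. We write $A\la B$ if $A\lesssim K^{C\epsilon}B$, where $K$ is the largest frequency involved and $C$ is absolute. This absorbs logarithms. Time integrals are over an interval $J\subset[0,T']$.

By a smooth real partition of unity, dilated from $K=1$, we split $u_K=\sum_Au_A$ into $O(1)$ pieces $u_A=P_Au$. The \emph{cells} $A=B(\xi_A,\beta K)$ satisfy $K/2\le|\xi_A|\le2K$, and the partition is symmetric under $A\mapsto-A$. For a given $K$ put
$$\ell=U'+u_{\le K/D},\qquad h=u_{\le DK}-u_{\le K/D},\qquad H=F(U'+u)-F(\ell+h).$$
By \eqref{rem}, $u_A$ solves
\begin{equation}\label{uA}
(i\partial_t+\Delta)u_A=\mathcal F_A:=P_A(Wh+\ell^2\bar h)+\mathcal G_A ,
\end{equation}
where
$$W=2|\ell|^2+|h|^2,\qquad\mathcal G_A=P_A(2\ell|h|^2+\bar\ell h^2+H-f)+\mathcal R .$$
We remove the term $\ell^2\bar h$ by setting
$$y_A=\Delta^{-1}\overline{u_{-A}},\qquad w_A=u_A-\tfrac12\ell^2y_A .$$
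The spectrum of $w_A$ lies in $B(\xi_A,2\beta K)$. Since $i\partial_ty_A=\Delta y_A-\Delta^{-1}\overline{\mathcal F_{-A}}$, we obtain $(i\partial_t+\Delta-W)w_A=g_A$ with
\begin{equation}\label{gA}
\begin{split}
g_A={}&[P_A,W]h+[P_A,\ell^2]\bar h+\mathcal G_A+\tfrac12W\ell^2y_A+\tfrac12\ell^2\Delta^{-1}\overline{\mathcal F_{-A}}\\
&-\nabla(\ell^2)\cdot\nabla y_A-y_A\big(\nabla\ell\cdot\nabla\ell+\ell\,(i\partial_t+\Delta)\ell\big).
\end{split}
\end{equation}
By \eqref{bern}, $K^{-2}\|\ell\|_{L^\infty}^2$ is small. A Neumann series therefore gives
\begin{equation}\label{dom}
|w_A|\lesssim u_A^*+u_{-A}^*,\qquad|u_A|\lesssim w_A^*+w_{-A}^* .
\end{equation}
Define
$$\Lambda_A(J)=\sup\iint K^{-1}|\nabla W|(w_A^*)^2+|g_A|w_A^* ,$$
which is subadditive in $J$. For $N\lesssim M\le N$ we consider the hypothesis
\begin{equation}\label{hyp}
\begin{split}
&\Lambda_A(J)\le2N^\epsilon m_K\quad\text{for all cells of frequency }K>M,\\
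&\|\phi_{D/M}*q_M\|_{L^1(J\times\R^2)}\le2N^\epsilon M^2m_M .
\end{split}
\end{equation}
In \eqref{hyp} we also allow the trivial choice $w_A=u_A$, $W=0$, $g_A=\mathcal F_A$ for all cells. It will start the induction.

\begin{lemma}\label{L1}
Assume \eqref{hyp}, and let $K\ge\Gamma M$.

{\rm(a)} If the cells $A,B$ have frequencies $K$ and $L\in(M,2^{10}K]$, and $|\xi_A\pm\xi_B|\ge K/100$ for both signs, then
$$\iint(u_A^*)^2(u_B^*)^{3/2}\la K^{-1/2}m_L^{3/4}m_K .$$

{\rm(b)} If $M\le L\le K/32$, then $\iint(u_K^*)^2(b_L^*)^{3/2}\la L^{1-\sigma}m_K$.

{\rm(c)} The estimate $\iint(u_K^*)^2\omega\la K^{1-\sigma}m_K$ holds for $\omega=1+(u_{\le L}^*)^3$ with $L\le D^2K$. It also holds for $\omega=|\nabla(u_L(\cdot+x')\overline{u_{L'}}(\cdot+x''))|$ with $L,L'>M$ in $[D^{-2}K,D^2K]$, uniformly in $x',x''$.
\end{lemma}
\begin{proof}
The function $K^{-1}w_A(t/K^2,x/K)$ is a wave with $X\la m_K$ on an interval of length $\lesssim K^2$. Let $e$ be a flow without source, with mass $E$, spread at most $\beta_0K$ and velocity $V_0$, where $2^{-20}K\le|2\xi_A-V_0|\le2^{20}K$. After rescaling, Proposition \ref{PW}(a) gives
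\begin{equation}\label{sc}
\iint(\mu*e)^{3/4}(w_A^*)^2\la K^{-1/2}E^{3/4}m_K
\end{equation}
for every probability measure $\mu$.

(a) The function $\phi_{1/(\beta L)}*|w_B|^2\gtrsim|w_B|^2$ is a flow with velocity $2\xi_B$ and spread $C\beta L\le\beta_0K$. Its mass and source are $\la m_L$. Apply \eqref{sc} to its majorant \eqref{maj}, for all four combinations of $\pm A$ and $\pm B$, and use \eqref{dom}.

(b) By \eqref{en}, $\phi_{D/M}*e_M$ is a flow with velocity $0$. Its spread is $CM\le\beta_0K$. This follows from \eqref{loc}, \eqref{bern} and
$$|Y|\le|\Delta a|+C(1+\|a\|_{L^\infty})e_M^{1/2}.$$
Its mass and source are $\la M^{2-2\sigma}$ by \eqref{qp} and \eqref{hyp}. Also $b_M^2\lesssim1+\phi_{D/M}*e_M$ by \eqref{loc}. So \eqref{maj}, \eqref{sc} and \eqref{dom} give
$$\iint(u_K^*)^2(b_M^*)^{3/2}\la(1+K^{-1/2}M^{3(1-\sigma)/2})m_K\lesssim M^{1-\sigma}m_K .$$
For larger $L$ we use $|u_{L'}|^2+|\nabla u_{L'}|\lesssim L'u_{L'}^*$. It implies $b_L^*\la b_M^*+\sum_{M<L'\le L}L'u_{L'}^*$, and the sum is handled by (a).

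(c) Proposition \ref{PW}(b), rescaled, and \eqref{dom} give $\iint(u_L^*)^5\la L\,m_L^{5/2}$ for $L>M$. With H\"older's inequality, and with (b) for the frequencies up to $K/32$, this settles the first weight.

For the second weight split $u_L,u_{L'}$ into cells and write each piece as $w+\frac12\ell^2y$. The terms containing only the functions $w$ contribute $\la Km_K^2$ by Proposition \ref{PW}(b) and \eqref{dom}. In the other terms the gradient costs $K$, the factor $y$ gains $K^{-2}$, and the remaining factor is $O(K)$ in $L^\infty$. They are thus bounded by averages of products of translates of $|\ell|^2$ and $|u_L|+|u_{L'}|$. These are covered by the first weight.
\end{proof}

From now on put $M'=2^{10}D\Gamma M$.

\begin{lemma}\label{L2}
Assume \eqref{hyp}.

{\rm(a)} Let $A_1,A_2,A_3$ be cells of frequencies $K_1\ge K_2\ge K_3>M$ with $K_1\ge2^{10}\Gamma M$. Suppose $|\xi_{A_1}\pm\xi_{A_2}\pm\xi_{A_3}|\le K_1/100$ for some choice of signs. If $M\le L\le2^{-15}K_1$, then
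$$\iint u_{A_1}^*u_{A_2}^*u_{A_3}^*(b_L^*)^{1/2}\la K_1^{-\sigma/3}m_{K_1}.$$

{\rm(b)} Let $K\ge M'$ and $P=p(-i\nabla/K)$, with $p$ smooth and supported in $|\xi|\le4$. Then $\iint|PH|\,b_K^*\la K^{1-\sigma/3}m_K$.
\end{lemma}
\begin{proof}
(a) Consider the metric $\min_\pm|\xi\pm\xi'|$. We claim that one cell $B$ has distance at least $K_1/20$ from the other two, and that these two have frequencies at least $2^{-10}K_1$.

If $K_3\le2^{-10}K_1$, take $B=A_3$. Otherwise all three frequencies are large enough. If all distances were less than $K_1/10$, every signed sum of the centres would lie within $K_1/5$ of an odd multiple of $\xi_{A_1}$. This contradicts the assumption, and the claim follows from the triangle inequality.

It thus suffices to estimate $\iint(u_A^*)^2u_B^*(b_L^*)^{1/2}$, where $A$ is one of the other two cells. By H\"older's inequality and Lemma \ref{L1}(a),(b) this is
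$$\la(K_1^{-1/2})^{2/3}(K_1^{1-\sigma})^{1/3}m_{K_1}.$$

(b) Expand $H$ into products of three factors, each of which is $U'+u_{\le M}$ or some $u_L$ with $L>M$. The largest frequency is $K_1>DK$, while the output has frequency at most $4K$. The kernel of $P$ can be moved onto $b_K^*$.

If no factor is $U'+u_{\le M}$, use (a) together with $b_K^*\lesssim K(b_K^*)^{1/2}$. This gives $KK_1^{-\sigma/3}m_{K_1}$. Otherwise the other two factors have frequencies $\sim K_1$, and $|U'+u_{\le M}|\lesssim(b_K^*)^{1/2}$. Then Lemma \ref{L1}(b) gives $K^{1-\sigma}m_{K_1}$. The losses $K_1^{C\epsilon}$ are absorbed by $m_{K_1}$ when we sum over $K_1$.
\end{proof}

\begin{lemma}\label{L3}
Assume \eqref{hyp}. Then for all $K\ge M'$ and all cells $A$ of frequency $K$
$$\Lambda_A(J)\la K^{-\sigma/3}m_K,\qquad\|\phi_{D/K}*q_K\|_{L^1(J\times\R^2)}\la K^{2-\sigma/3}m_K ,$$
where $\Lambda_A$ is formed with the normal form $w_A=u_A-\frac12\ell^2y_A$.
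\end{lemma}
\begin{proof}
Write $b=b_{K/D}$, so that $|\ell|^2+|\nabla\ell|\lesssim b$. The function $h$ consists of $O(1)$ dyadic pieces $u_L$. By Lemma \ref{L1}(b),(c),
\begin{equation}\label{good}
\iint u_L^*u_{L'}^*\,\omega\la K^{1-\sigma}m_K
\end{equation}
for any two such pieces, if $\omega$ is a translate of
$$1+|\ell|^3+|h|^3,\qquad|\nabla|h|^2|\qquad\text{or}\qquad|\nabla|P_{\le K}h|^2| .$$
The same holds for translates of $b^{3/2}$, provided $L,L'\ge K/100$. Products of translates are reduced to these cases by Young's inequality. We also use that $\ell$ and $h$ are $O(K)$ and $b$ is $O(K^2)$.

For a multiplier $P$ at scale $K$, the commutator $[P,V]h$ is bounded by an average of products of translates of $K^{-1}|\nabla V|$ and $|h|$. This is the mean value theorem.

\smallskip\noindent{\bf 1.} We estimate $\Lambda_A$. By \eqref{dom}, $w_A^*\lesssim u_A^*+u_{-A}^*\lesssim u_K^*\lesssim K^{-1}b_K^*$. Since $|\nabla W|\lesssim b^{3/2}+|\nabla|h|^2|$, the first term in $\Lambda_A$ is covered by \eqref{good}. We go through the terms of \eqref{gA}.

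{\bf a.} The commutators are covered by \eqref{good}. In those containing $\ell$, only pieces of $h$ with frequency at least $K/4$ contribute.

{\bf b.} Consider $\mathcal G_A$. In $P_A(2\ell|h|^2+\bar\ell h^2)$ split both factors $h$ into cells. Together with $\pm A$ they satisfy the assumption of Lemma \ref{L2}(a), which we apply with $L=K/D$. The term $P_AH$ is covered by Lemma \ref{L2}(b). The terms $P_Af$ and $\mathcal R$ are $O(K^{-10})$ in $L^2$.

{\bf c.} The term $\ell^2\Delta^{-1}\overline{\mathcal G_{-A}}$ is treated as in b, because $K^{-2}|\ell|^2\lesssim1$. The rest of $\ell^2\Delta^{-1}\overline{\mathcal F_{-A}}$, and the term $W\ell^2y_A$, are bounded by averages of products of translates of $K^{-1}(|\ell|^3+|h|^3)$ and $|u_L|$. So \eqref{good} applies.

{\bf d.} The terms $\nabla(\ell^2)\cdot\nabla y_A$ and $y_A\nabla\ell\cdot\nabla\ell$ are $\lesssim K^{-1}b^{3/2}u_K^*$.

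{\bf e.} By \eqref{rem}, $(i\partial_t+\Delta)\ell=P_{\le K/D}(F(\ell+h)+H)+O(1)$. For $H$ we use $|y_A\ell|\lesssim1$ and Lemma \ref{L2}(b). For the rest we use $|y_A\ell|\lesssim K^{-1}u_K^*$ and \eqref{good}.

\smallskip\noindent{\bf 2.} We estimate $q_K=-(\nabla a,i\nabla G)-(Z,iG)$. Let $P=P_{\le K}$, so that $v=\ell+Ph$. Then $G=PH+G_1+G_2+G_3$ with
\begin{align*}
G_1&=[P,2|\ell|^2]h+[P,\ell^2]\bar h,\\
G_2&=P(2\ell|h|^2+\bar\ell h^2)-2\ell|Ph|^2-\bar\ell(Ph)^2,\\
G_3&=P(|h|^2h)-|Ph|^2Ph .
\end{align*}
All these have spectrum in $|\xi|\le6K$, so a gradient costs $K$. The terms in which all pieces of $h$ have frequency at most $K/8$ cancel. Convolution with $\phi_{D/K}$ annihilates frequencies above $K/D$.

We split $\nabla a=\nabla(\ell-U')+\nabla Ph$ and $Z=Z_0+Z_1$, where $Z_0=F(\ell)-F(U')+2(\ell-U')$. We call $\nabla(\ell-U')$ and $Z_0$ the low parts. They have spectrum in $|\xi|\le6K/D$, and $K|\nabla(\ell-U')|+|Z_0|\lesssim Kb$.

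{\bf a.} The contribution of $PH$ is covered by Lemma \ref{L2}(b), since $K|\nabla a|+|Z|\lesssim Kb_K$.

{\bf b.} The low parts paired with $G_1$ are annihilated, because $G_1$ has spectrum in $|\xi|\ge K/2$.

{\bf c.} When the low parts are paired with $G_2$ or $G_3$, each surviving term contains two pieces of $h$ with frequency at least $K/100$. The other factors are bounded by translates of $K(b^{3/2}+|h|^3)$, so \eqref{good} applies.

{\bf d.} In $(\nabla Ph,i\nabla G_1)$ both pieces of $h$ in a surviving term have frequency at least $K/100$. The commutator bound and \eqref{good} give $K^2\cdot K^{-1}\cdot K^{1-\sigma}m_K$.

{\bf e.} In $(\nabla Ph,i\nabla G_2)$ split the three factors $h$ into cells. The largest frequency is at least $K/4$, and the surviving triples satisfy the assumption of Lemma \ref{L2}(a). We obtain $K^{2-\sigma/3}m_K$.

{\bf f.} Write $G_3=[P,|h|^2]h+V\,Ph$ with the real function $V=|h|^2-|Ph|^2$. The commutator has spectrum in $|\xi|\lesssim K$ and is covered by \eqref{good}. For the second term we use the cancellation
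$$(\nabla Ph,i\nabla(V\,Ph))=(\nabla Ph,i\,Ph\,\nabla V).$$
This is $\lesssim K(h^*)^2|\nabla V|$, so \eqref{good} applies again.

{\bf g.} Finally $|Z_1|\lesssim(1+|\ell|^2+|Ph|^2)|Ph|$. Its product with $G_1+G_2+G_3$ contains two factors $h$. The other factors are bounded by translates of $K(1+|\ell|^3+|h|^3)$, and \eqref{good} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PA}]
Let $C_2$ be a large absolute constant and put $\delta_k=N^{-C_2/\sigma+k\epsilon}$. Choose $k_0$, independent of $N$, with $\delta_{k_0}\ge N$, and put
$$M_k=(2^{10}D\Gamma)^{k-k_0}N\qquad(0\le k\le k_0).$$
All $M_k$ are comparable to $N$, and $M_{k+1}=M_k'$. We show by induction that \eqref{hyp} holds for $M=M_k$, with $1$ in place of $2N^\epsilon$, on every interval $J\subset[0,T']$ of length at most $\delta_k$.

For $k=0$ we take $w_A=u_A$ and $W=0$. Since $\|u\|_{H^\sigma}\lesssim N$, Theorem \ref{LWP} gives $\|u\|_{S^\sigma(J)}\lesssim N$ and $\|\N(u)\|_{N^\sigma(J)}\lesssim\delta_0^\sigma N^3$. As $\|h^*\|_{L^p}\le\|h\|_{L^p}$ for $p\ge2$, we get
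$$\Lambda_A(J)\lesssim\delta_0^\sigma N^4m_K\le N^{-1}m_K .$$
Bernstein's inequality also gives $\|q_{M_0}\|_{L^1(J\times\R^2)}\lesssim\delta_0^\sigma N^{C}\le1$.

Assume the claim for $k$. An interval of length at most $\delta_{k+1}$ is a union of at most $2N^\epsilon$ intervals of length at most $\delta_k$. So \eqref{hyp} holds on it for $M=M_k$. Since $\epsilon$ is small and $N$ is large, Lemma \ref{L3} gives
\begin{equation}\label{fin}
\Lambda_A(J)\le K^{-\sigma/4}m_K,\qquad\|\phi_{D/K}*q_K\|_{L^1}\le K^{2-\sigma/4}m_K\qquad(K\ge M_{k+1}).
\end{equation}
This implies the claim for $k+1$.

In the last step we obtain \eqref{fin} on $J=[0,T']$ for all $K\ge N$. Since $\int q_Ndx=\int\phi_{D/N}*q_N\,dx$, the first assertion of the proposition follows. As $W$ is real,
$$\|w_A(t)\|_{L^2}^2\le\|w_A(0)\|_{L^2}^2+2\Lambda_A(J).$$
Using \eqref{dom} and summing over the cells gives the second assertion.
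\end{proof}

\end{document}
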